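\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,enumitem}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\title[Uniqueness of fractional Sobolev extremals]{Uniqueness of extremals for the sharp fractional Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the sharp Sobolev inequality for the Gagliardo seminorm,
$$
S\,\|u\|_{Np/(N-sp)}^p\le\iint\frac{|u(x)-u(y)|^p}{|x-y|^{N+sp}}\,dx\,dy ,
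$$
has exactly one extremal function up to multiples, translations and dilations, for all $N\ge1$, $0<s<1$ and $1<p\le2$ with $sp<N$. For the same range of $p$ we prove uniqueness of the Hardy--Sobolev extremal, of the least energy solution of $(-\Delta_p)^su+u^{p-1}=u^{q-1}$, and of the extremal for the subcritical weighted embeddings on a ball. The last two results include the Trudinger--Moser index $sp=N=1$. When the energy is $\|(-\Delta)^{s/2}u\|_p$ with $0<s<2$, we obtain uniqueness for every $1<p<N/s$. In particular, in dimensions one and two the optimizer of the Hardy--Littlewood--Sobolev inequality is unique up to symmetries for all admissible exponents. The proofs rest on a new way of combining two symmetric decreasing functions, under which the Sobolev deficit is subadditive.
\end{abstract}
\maketitle

\section{Introduction}
Our aim in this paper is to prove that the extremal functions of sharp fractional Sobolev inequalities are unique outside the Hilbert case. We treat both the Gagliardo seminorm and the $L^p$ norm of the fractional Laplacian.

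The model is the following first-order result.
\begin{thmA}[Aubin \cite{Aubin}, Talenti \cite{Talenti}]
Let $1<p<N$. The quotient $\|\nabla u\|_p/\|u\|_{Np/(N-p)}$ is minimized by the multiples, translates and dilates of $(1+|x|^{p/(p-1)})^{-(N-p)/p}$.
\end{thmA}
It is well known that there are no other minimizers. After symmetrization the Euler--Lagrange equation is an ordinary differential equation, and it can be solved explicitly.

No such reduction is available for fractional orders. For $0<s<1$ and $p\ge1$ the Gagliardo seminorm is given by
\[
 [u]_{s,p}^p=\int_{\R^N}\int_{\R^N}\frac{|u(x)-u(y)|^p}{|x-y|^{N+sp}}\,dx\,dy .
\]
For $p=2$, Lieb \cite{Lieb} found all extremals of the corresponding Sobolev inequality by using conformal invariance. For $p=1$, Frank and Seiringer \cite{FS} showed that the extremals are the multiples of characteristic functions of balls. At the limiting index $sp=N$, Le and Wei \cite{LeWei} recently proved that the Trudinger--Moser exponent proposed by Parini and Ruf \cite{PR} is sharp and admissible for every $p>1$. They identify the optimal concentrating profile only when $p=2$, by a monotone transport argument which goes back to Calvez and Carrillo \cite{CC}.

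For general $p$ with $sp<N$, put $p^*=Np/(N-sp)$ and $D^{s,p}=\{u\in L^{p^*}(\R^N):[u]_{s,p}<\infty\}$. Extremals exist, and they have the following properties.
\begin{thmB}[Brasco, Mosconi and Squassina \cite{BMS}]
Let $p>1$, $0<s<1$ and $sp<N$. Every minimizer $U$ of $[u]_{s,p}/\|u\|_{p^*}$ in $D^{s,p}$ is bounded, has constant sign, and is radially symmetric and monotone about some point. Moreover, $|x|^{(N-sp)/(p-1)}U(x)$ has a finite nonzero limit at infinity.
\end{thmB}
Theorem B does not say whether two minimizers have the same shape. We are not aware of an answer to this question for any $p\notin\{1,2\}$. We will show that the answer is positive for $1<p\le2$, in every dimension and for every order.

All functions below are real-valued, and symmetric decreasing means nonnegative, radial and nonincreasing. We write $B_R$ for the ball of radius $R$ centered at the origin, with $B_\infty=\R^N$. For $0\le\beta<N$ set
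\[
 d\mu=|x|^{-\beta}dx,\qquad \|u\|_{q,\beta}=\|u\|_{L^q(\R^N,\mu)} .
\]
Our main result is the following.
\begin{theorem}\label{th:main}
Let $N\ge1$, $0<s<1$, $1<p\le2$ and $0\le\beta<sp<N$, and put $q=p(N-\beta)/(N-sp)$. There is a symmetric decreasing function $U$ such that the minimizers of
\begin{equation}\label{eq:main}
 \inf_{0\ne u\in D^{s,p}}\frac{[u]_{s,p}^p}{\|u\|_{q,\beta}^p}
\end{equation}
are exactly the functions $aU(t(x-x_0))$ with $a\ne0$ and $t>0$. Here $x_0\in\R^N$ is arbitrary if $\beta=0$, and $x_0=0$ if $\beta>0$.
\end{theorem}
The case $\beta=0$ is the Sobolev inequality. For $\beta>0$ the existence of minimizers is due to Marano and Mosconi \cite{MM}, and the Hilbert case was studied by Musina and Nazarov \cite{MN}.

As in \cite{FS,LeWei}, we start from the kernel which represents the seminorm on radial functions. We describe a symmetric decreasing function $u$ of unit norm by the logarithmic derivative $h_u$ of its mass function $\int_{B_r}u^q\,d\mu$. In probability this quantity is called the reversed hazard rate \cite{SS}. Given two such functions, we define their \emph{join} $u_0\sqcup u_1$ to be the function of unit norm whose rate is $\max(h_{u_0},h_{u_1})$. If $S$ denotes the infimum in \eqref{eq:main}, the central estimate is
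\begin{equation}\label{eq:intro}
 [u_0\sqcup u_1]_{s,p}^p-S\le\bigl([u_0]_{s,p}^p-S\bigr)+\bigl([u_1]_{s,p}^p-S\bigr).
\end{equation}
So the join of two extremals is an extremal. A strong comparison principle then shows that the rates of two extremals cannot cross, and a dilation finishes the proof. The argument needs no extension problem, no linearization and no regularity theory. A different parametrization by mass was used by Delgadino, Yan and Yao \cite{DYY} to prove uniqueness for aggregation-diffusion equations through convexity.

\subsection{Ground states and extremals on balls}
The same comparison principle applies to problems without dilation invariance. We put $p^*=\infty$ when $sp=N$, and we write $X(B_1)$ for the functions in $W^{s,p}(\R^N)$ which vanish outside $B_1$.
\begin{theorem}\label{th:apps}
Let $N\ge1$, $0<s<1$, $1<p\le2$ and $sp\le N$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
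\item Let $p<q<p^*$. Then
\begin{equation}\label{eq:ground}
 \inf_{0\ne u\in W^{s,p}(\R^N)}\frac{[u]_{s,p}^p+\|u\|_p^p}{\|u\|_q^p}
\end{equation}
has exactly one minimizer up to multiples and translations.
\item Let $0\le\beta<N$, $q>p$ and $q(N-sp)<p(N-\beta)$. Then
\begin{equation}\label{eq:ball}
 \inf_{0\ne u\in X(B_1)}\frac{[u]_{s,p}^p}{\|u\|_{q,\beta}^p}
\end{equation}
has exactly one minimizer up to multiples.
\end{enumerate}
\end{theorem}
Part (i) says that the positive least energy solution of $(-\Delta_p)^su+u^{p-1}=u^{q-1}$ is unique up to translations. For $p=2$ this was proved by Frank and Lenzmann \cite{FL} in dimension one and by Frank, Lenzmann and Silvestre \cite{FLS} in all dimensions. Their results also cover solutions of Morse index one, and their proofs use the local extension of the linear operator $(-\Delta)^s$. For part (ii) with $p=2$ and $\beta=0$, see Dieb, Ianni and Salda\~na \cite{DIS} and Fall and Weth \cite{FW}. When $sp=N=1$, part (ii) gives a unique maximizer for each moment $\int_{-1}^1|u|^q|x|^{-\beta}dx$, $q>p$, in the singular Trudinger--Moser problem of \cite{LeWei}, for all $1/2\le s<1$.

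\subsection{The fractional Laplacian in $L^p$}
Let $0<\lambda<N$ and $1<p,r<\infty$ with $1/p+1/r+\lambda/N=2$. The Hardy--Littlewood--Sobolev inequality states that
\begin{equation}\label{eq:hls}
 I(f,g):=\iint\frac{f(x)g(y)}{|x-y|^\lambda}\,dx\,dy\le C_*\|f\|_p\|g\|_r ,
\end{equation}
where $C_*$ denotes the best constant. With $s=N-\lambda$ and $f=(-\Delta)^{s/2}u$, it is equivalent to the sharp inequality $\|u\|_{p^*}\le C\|(-\Delta)^{s/2}u\|_p$.

Lieb \cite{Lieb} proved that optimal pairs always exist, and he determined them when $p=r$, $p=2$ or $r=2$. When $\lambda=N-2$ the Euler--Lagrange system is local and uniqueness is known \cite{Lions,HV}. Chen, Li and Ou \cite{CLO} studied the symmetry of positive solutions of the general integral system. We settle uniqueness for all orders below two, with no restriction on $p$.
\begin{theorem}\label{th:hls}
Let $\max(N-2,0)<\lambda<N$, and let $p,r$ be as above. There is a symmetric decreasing function $f_*$ such that, in every nontrivial optimal pair for \eqref{eq:hls}, the first function has the form $af_*(t(x-x_0))$ with $a\ne0$, $t>0$ and $x_0\in\R^N$. The second function is determined by the first up to a positive factor.
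\end{theorem}
In dimensions one and two this covers every admissible triple $(\lambda,p,r)$.

We do not prove uniqueness for the Gagliardo seminorm with $p>2$, since we use the concavity of $t\mapsto t^{p-1}$. At the index $sp=N$ this restricts us to $N=1$. We also do not treat \eqref{eq:hls} for $\lambda<N-2$, and all our statements concern extremals rather than arbitrary positive solutions.

Section \ref{sec:cube} contains a lemma about functions on a discrete cube. In Section \ref{sec:join} we combine it with the radial kernel to prove \eqref{eq:intro}. The comparison principle and Theorem \ref{th:main} are proved in Section \ref{sec:comp}, and Theorem \ref{th:apps} in Section \ref{sec:apps}. Section \ref{sec:hls} treats the Hardy--Littlewood--Sobolev inequality.

\section{A lemma on the discrete cube}\label{sec:cube}
We begin with the combinatorial part of the argument. Let $e_1,\dots,e_n$ be the unit vectors and $\one=(1,\dots,1)$. For $F:\{0,1\}^n\to\R$ and $\xi_i=0$ put $\Delta_iF(\xi)=F(\xi+e_i)-F(\xi)$. We assume that there are numbers $\theta_j\in(0,1]$ such that
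\begin{equation}\label{eq:P}
 \Delta_iF(\xi+e_j)\le\theta_j\,\Delta_iF(\xi)\qquad\text{whenever }i<j\text{ and }\xi_i=\xi_j=0 .
\end{equation}
If all $\theta_j$ equal one, this is submodularity. In general it is not, since $\Delta_iF$ may be negative. The proof below adapts the observation of Topkis \cite{Topkis} that partial minimization preserves submodularity.

\begin{lemma}\label{lem:cube}
If $F$ satisfies \eqref{eq:P}, then for every $\xi\in\{0,1\}^n$ there is $\xi^*\in\{0,1\}^n$ with $\xi_n^*=0$ and
\[
 F(\one)+F(\xi^*)\le F(\xi)+F(\one-\xi).
\]
\end{lemma}
\begin{proof}
We use induction on $n$. For $n=1$ take $\xi^*=0$. For $n\ge2$ define
\[
 W(\xi_2,\dots,\xi_n)=\min_{\xi_1\in\{0,1\}}F(\xi_1,\dots,\xi_n).
\]
We claim that $W$ satisfies \eqref{eq:P} with the same numbers $\theta_j$.

Fix $1<i<j$ and all coordinates other than $\xi_1,\xi_i,\xi_j$. Let $F_{abc}$ be the value of $F$ at $(\xi_1,\xi_i,\xi_j)=(a,b,c)$, and put $G_{ab1}=F_{ab1}$ and $G_{ab0}=\theta_jF_{ab0}$. By \eqref{eq:P} for the pairs $(1,j)$ and $(i,j)$, the difference $D_{ab}=G_{ab1}-G_{ab0}$ is nonincreasing in $a$ and in $b$. Choose $a'$ to minimize $G_{a01}$ and $a''$ to minimize $G_{a10}$. The claim amounts to
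\begin{equation}\label{eq:claim}
 \min_aG_{a11}+\min_aG_{a00}\le G_{a'01}+G_{a''10}.
\end{equation}
If $a'\le a''$, then $D_{a''1}\le D_{a'0}$. This reads $G_{a''11}+G_{a'00}\le G_{a'01}+G_{a''10}$, which gives \eqref{eq:claim}.

Otherwise $a'=1$ and $a''=0$. The choice of $a''$ and \eqref{eq:P} for the pair $(1,i)$ give
\[
 0\le G_{110}-G_{010}\le\theta_i(G_{100}-G_{000}).
\]
Since $\theta_i\le1$, it follows that $G_{110}-G_{010}\le G_{100}-G_{000}$. Adding $D_{11}\le D_{10}$, we obtain $G_{111}+G_{000}\le G_{101}+G_{010}$. So \eqref{eq:claim} holds in this case too.

The statement of the lemma is symmetric in $\xi$ and $\one-\xi$, so we may assume $\xi=(1,\xi')$. By \eqref{eq:P}, the positive part $(\Delta_1F)_+$ is nonincreasing in each of the other coordinates. Hence
\[
 F(\one)-W(\one)=(\Delta_1F(0,\one))_+\le(\Delta_1F(0,\xi'))_+=F(\xi)-W(\xi').
\]
The induction hypothesis gives $\xi''$, with last coordinate zero, such that
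\[
 W(\one)+W(\xi'')\le W(\xi')+W(\one-\xi')\le W(\xi')+F(\one-\xi).
\]
Add the last two inequalities, and choose $\xi^*=(\xi_1^*,\xi'')$ with $F(\xi^*)=W(\xi'')$.
\end{proof}

\section{Radial reduction and the join inequality}\label{sec:join}
Fix $q>1$ and $0\le\beta<N$. In Sections \ref{sec:join}--\ref{sec:apps} we assume $0<s<1$ and $1<p\le2$, and we write
\[
 \En(u)=[u]_{s,p}^p+c\|u\|_p^p,\qquad c\in\{0,1\},
\]
where the last term is absent if $c=0$.

\subsection{The radial kernel}
For $\sigma>\max(N-2,0)$ let $k_\sigma(x,y)$ be the mean of $|x'-y|^{-\sigma}$ over the sphere $|x'|=|x|$. This kernel is symmetric and depends only on $|x|$ and $|y|$. It may replace $|x-y|^{-\sigma}$ in any integral whose other factors are radial. Away from the origin we have $\Delta|x|^{-\sigma}=\sigma(\sigma+2-N)|x|^{-\sigma-2}>0$. Spherical means of a strictly subharmonic function increase with the radius, so
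\begin{equation}\label{eq:mono}
 k_\sigma(x,y)\ \text{is strictly increasing in }|x|\text{ for }|x|<|y| .
\end{equation}
For $N=1$ the sphere has two points, and \eqref{eq:mono} follows from strict convexity.

The next lemma describes the effect of moving mass outward inside a ball.
\begin{lemma}\label{lem:inner}
Let $\tau\ge0$, and let $\psi$ be continuous, increasing and strictly concave on $[\tau,\infty)$. Let $\rho_0,\rho_1\ge\tau$ be radial functions in $L^1(B_R,\mu)$, with $\rho_1$ nonincreasing. Suppose that
\begin{equation}\label{eq:major}
 \int_{B_t}\rho_1\,d\mu\le\int_{B_t}\rho_0\,d\mu\quad(0<t\le R),\qquad\text{with equality at }t=R.
\end{equation}
Then for every $|y|>R$,
\[
 \int_{B_R}\psi(\rho_1(x))k_\sigma(x,y)\,dx\ge\int_{B_R}\psi(\rho_0(x))k_\sigma(x,y)\,dx ,
\]
and the inequality is strict unless $\rho_0=\rho_1$ almost everywhere.
\end{lemma}
\begin{proof}
Denote the two sides by $\Psi(\rho_1)$ and $\Psi(\rho_0)$. They are finite because $\psi$ grows at most linearly. Let $\varepsilon>0$ and let $\psi'$ be the right derivative. Concavity gives
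\[
 \Psi(\rho_1+\varepsilon)-\Psi(\rho_0+\varepsilon)\ge\int_{B_R}\omega\,(\rho_1-\rho_0)\,d\mu,
 \qquad\omega(x)=\psi'(\rho_1(x)+\varepsilon)\,k_\sigma(x,y)\,|x|^\beta .
\]
The three factors of $\omega$ are bounded, nonnegative and nondecreasing in $|x|$. So, up to null sets, the superlevel sets of $\omega$ are annuli $B_R\setminus B_t$. By \eqref{eq:major} the integral of $\rho_1-\rho_0$ over such an annulus is nonnegative. The layer cake formula shows that the right side is nonnegative, and we let $\varepsilon\downarrow0$.

If $\rho_0\ne\rho_1$, apply this inequality with $\rho_0$ replaced by $\bar\rho=(\rho_0+\rho_1)/2$. By strict concavity, $\Psi(\rho_1)\ge\Psi(\bar\rho)>(\Psi(\rho_0)+\Psi(\rho_1))/2$.
\end{proof}

Until Section \ref{sec:hls} we write $k=k_{N+sp}$, and we use the lemma with
\begin{equation}\label{eq:psi}
 \psi(\rho)=(\rho^{1/q}-t)^{p-1},\qquad\rho\ge t^q,\quad t\ge0 .
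\end{equation}
This function is strictly concave because $q>1$ and $p\le2$. Given $R$, we denote by $a|b$ the function which equals $a$ in $B_R$ and $b$ outside.

\begin{lemma}\label{lem:swap}
Suppose that the four functions $a_i|b_j$, $i,j\in\{0,1\}$, are symmetric decreasing and have finite energy. If $\rho_i=a_i^q$ are integrable and satisfy \eqref{eq:major}, and if $b_0\le b_1$, then
\[
 \En(a_1|b_1)-\En(a_0|b_1)\le\En(a_1|b_0)-\En(a_0|b_0).
\]
\end{lemma}
\begin{proof}
The energy of $a|b$ is the sum of a term depending only on $a$, a term depending only on $b$, and twice
\[
 C(a,b)=\int_{|y|>R}\int_{B_R}(a(x)-b(y))^pk(x,y)\,dx\,dy .
\]
So it suffices to prove the inequality for $C$. By Tonelli's theorem,
\[
 C(a,b_0)-C(a,b_1)=p\int_{|y|>R}\int_{b_0(y)}^{b_1(y)}\int_{B_R}(a(x)-t)^{p-1}k(x,y)\,dx\,dt\,dy .
\]
By Lemma \ref{lem:inner} and \eqref{eq:psi}, the innermost integral is at least as large for $a=a_1$ as for $a=a_0$.
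\end{proof}

\subsection{The join of two profiles}
We regard radial functions also as functions of $v=\mu(B_{|x|})\in(0,\infty)$. Then $d\mu$ becomes $dv$, and dilations in $x$ become dilations in $v$. Let $\K=\K_q$ be the set of nonnegative, nonincreasing, right-continuous functions $u$ with $\int_0^\infty u^q\,dv=1$. We call its elements profiles. The mass and the rate of $u$ are
\[
 M_u(v)=\int_0^vu^q,\qquad h_u=\frac{u^q}{M_u}=(\log M_u)' .
\]
The rate is right-continuous, and it does not change when $u$ is multiplied by a positive constant. A profile is recovered from its rate by
\begin{equation}\label{eq:recover}
 M_u(v)=\exp\Bigl(-\int_v^\infty h_u\Bigr),\qquad u^q=h_uM_u .
\end{equation}
For $u_0,u_1\in\K$ define
\[
 h=\max(h_{u_0},h_{u_1}),\qquad M(v)=\exp\Bigl(-\int_v^\infty h\Bigr),\qquad u_0\sqcup u_1=(hM)^{1/q}.
\]
We have $M'=hM$ and $M(\infty)=1$, and $M(0+)=0$ because $M\le M_{u_0}$. So the join has norm one, mass $M$ and rate $h$.

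Call a profile \emph{polygonal} if it is continuous, piecewise linear in $v$ with finitely many pieces, constant near zero and compactly supported. Let $u_0,u_1$ be polygonal with different supports, and let $[0,L]$ be the smaller support. Near zero both rates equal $1/v$. Near $L$ and beyond it, the profile with the smaller support has the smaller rate. On the remaining compact interval, $h_{u_0}-h_{u_1}$ is continuous, and it is real analytic on each of finitely many closed pieces. Hence there are points
\begin{equation}\label{eq:blocks}
 0=v_0<v_1<\dots<v_{n-1}<L<v_n=\infty
\end{equation}
such that the rates agree at $v_1,\dots,v_{n-1}$ and their difference does not change sign in any $I_j=(v_{j-1},v_j)$.

For $\xi\in\{0,1\}^n$ let $h^\xi$ be the continuous function which equals, on $I_j$, the larger rate if $\xi_j=1$ and the smaller rate if $\xi_j=0$. Define $M^\xi$ and $u^\xi$ from $h^\xi$ by \eqref{eq:recover}. The function $u^\xi$ is continuous, and on each $I_j$ it is a constant multiple of $u_0$ or of $u_1$. It is therefore a polygonal profile. The profiles $u_0$ and $u_1$ correspond to opposite vertices of the cube, and $u^{\one}=u_0\sqcup u_1$.

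\begin{lemma}\label{lem:cont}
The join maps $\K\times\K$ into $\K$, and it is continuous for the $L^q$ norm.
\end{lemma}
\begin{proof}
If two sequences of profiles converge in $L^q$, then their rates converge in $L^1(\varepsilon,\infty)$ for every $\varepsilon>0$. So the functions $M$ converge uniformly on $(\varepsilon,\infty)$, and the functions $hM$ converge in $L^1(\varepsilon,\infty)$. These functions and their limit all have integral one, so they converge in $L^1(0,\infty)$. This proves continuity. Pairs of polygonal profiles with different supports are dense, and their joins are nonincreasing. Hence every join is nonincreasing.
\end{proof}

For $0<R\le\infty$ put
\[
 S(R)=\inf\{\En(u):u\in\K,\ u=0\text{ outside }B_R\}.
\]
\begin{proposition}\label{pr:join}
Let $u_0,u_1\in\K$, and suppose that $u_0$ vanishes outside $B_R$. Then
\begin{equation}\label{eq:join}
 \En(u_0\sqcup u_1)+S(R)\le\En(u_0)+\En(u_1).
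\end{equation}
\end{proposition}
\begin{proof}
\emph{Polygonal profiles.} Assume first that $u_0,u_1$ are polygonal with different supports. Each $u^\xi$ is a compactly supported Lipschitz function of $x$, so $F(\xi)=\En(u^\xi)$ is finite. Put
\[
 \eta_j=\int_{I_j}|h_{u_0}-h_{u_1}|<\infty .
\]
By \eqref{eq:recover}, raising a coordinate $\xi_j$ from zero to one has the following effects.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item We have $M^{\xi+e_j}\le M^\xi$ everywhere. On $[v_j,\infty)$ the masses agree and so do the profiles.
\item We have $e^{\eta_j/q}u^{\xi+e_j}\ge u^\xi$ everywhere, with equality on $(0,v_{j-1}]$.
\end{enumerate}
Let $i<j$ and $\xi_i=\xi_j=0$, and cut at the sphere corresponding to $v_i$. By (a) for the index $i$ and (b) for the index $j$, we can write
\[
 u^\xi=a_0|b_0,\quad u^{\xi+e_i}=a_1|b_0,\quad
 e^{\eta_j/q}u^{\xi+e_j}=a_0|b_1,\quad e^{\eta_j/q}u^{\xi+e_i+e_j}=a_1|b_1 ,
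\]
where $a_0^q,a_1^q$ satisfy \eqref{eq:major} and $b_0\le b_1$. Since $\En$ is homogeneous of degree $p$, Lemma \ref{lem:swap} gives
\[
 e^{p\eta_j/q}\,\Delta_iF(\xi+e_j)\le\Delta_iF(\xi).
\]
This is \eqref{eq:P} with $\theta_j=e^{-p\eta_j/q}$. Lemma \ref{lem:cube} provides $\xi^*$ with $\xi_n^*=0$ and
\[
 \En(u_0\sqcup u_1)+\En(u^{\xi^*})\le\En(u_0)+\En(u_1).
\]
Since $\xi^*_n=0$, the profile $u^{\xi^*}$ has the smaller of the two supports. Thus $\En(u^{\xi^*})\ge S(R)$, and \eqref{eq:join} follows.

\emph{Approximation.} Every $u\in\K$ of finite energy is the $L^q(\mu)$ limit of polygonal profiles $u_m$ with $\limsup\En(u_m)\le\En(u)$. Moreover, $u_m$ can be taken to vanish outside $B_R$ if $u$ does.

To see this, first replace $u$ by $\min((u-\varepsilon)_+,1/\varepsilon)$, which does not increase the energy. Shrink the support by a dilation close to the identity, which changes the energy by a factor close to one. Next convolve with a symmetric decreasing mollifier, and truncate slightly below the maximum. Neither step increases the energy. The result is symmetric decreasing, Lipschitz, compactly supported and constant near the origin. Its piecewise linear interpolants in $v$ converge uniformly, with bounded Lipschitz constants in $x$, so their energies converge by dominated convergence. Finally, normalize.

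Approximate $u_0$ and $u_1$ in this way. After a further small shrinking we may assume that the two supports differ. By Lemma \ref{lem:cont} the joins converge almost everywhere along a subsequence, and Fatou's lemma gives \eqref{eq:join}.
\end{proof}

\section{Comparison of minimizers and the Sobolev extremal}\label{sec:comp}
We use the following rearrangement facts, for functions $u$ whose level sets $\{|u|>t\}$, $t>0$, have finite measure. Let $u^\star$ be the symmetric decreasing rearrangement of $|u|$, and let $sp\le N$. By \cite{AL} and \cite[Theorem~A.1]{FS}, we have $[u^\star]_{s,p}\le[u]_{s,p}$. Since $p>1$, finite equality holds only if $u$ is a multiple of a translate of $u^\star$. Also $\|u\|_{q,\beta}\le\|u^\star\|_{q,\beta}$, and for $\beta>0$ finite equality holds only if $|u|=u^\star$; see \cite[Theorem~3.4]{LL}.

In particular, a profile which attains $S(R)$ minimizes $\En(u)/\|u\|_{q,\beta}^p$ among all such functions vanishing outside $B_R$, whether monotone or not.

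\begin{proposition}\label{pr:comp}
Let $sp\le N$, $q>p$ and $0<R_0\le R_1\le\infty$. Suppose that $u_i\in\K$ attains $S(R_i)$ for $i=0,1$. If $h_{u_0}\ge h_{u_1}$ on some open interval on which $u_0>0$, then $h_{u_0}\ge h_{u_1}$ on $(0,\infty)$. In particular, this holds if $h_{u_0}>h_{u_1}$ at one point.
\end{proposition}
\begin{proof}
The last assertion follows from the first by right-continuity.

The join $u_0\sqcup u_1$ vanishes outside $B_{R_1}$, and Proposition \ref{pr:join} with $R=R_0$ shows that it attains $S(R_1)$. Put $Y=u_0$, and let the given interval correspond to the annulus $r_1<|x|<r_5$. The ratio $M_{u_0\sqcup u_1}/M_Y$ is nondecreasing, and it is constant on this annulus. Let $X$ be the multiple of $u_0\sqcup u_1$ for which $M_X=M_Y$ there. Since $X^q=h_XM_X$, we have
\begin{equation}\label{eq:XY}
 M_X\le M_Y\ \text{ in }B_{r_1},\qquad X=Y\ \text{ for }r_1<|x|<r_5,\qquad X\ge Y\ \text{ outside }B_{r_5}.
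\end{equation}
We must show that $X=Y$ everywhere.

Let $Z$ be equal to $X$ in $B_{r_5}$ and to $Y$ outside $B_{r_1}$. Multiplication by a compactly supported Lipschitz function preserves finiteness of the energy for functions in $L^p_{\rm loc}$. Writing $Z=\chi X+(1-\chi)Y$ with a cutoff $\chi$, we see that $\En(Z)<\infty$. Moreover, $Z$ has the same norm and the same support as $Y$. Therefore
\begin{equation}\label{eq:ZY}
 \En(Z)\ge\En(Y).
\end{equation}

Choose $r_1<r_2<r_3<r_4<r_5$ and a radial Lipschitz function $\zeta\le1$ such that
\[
 \zeta=1\text{ in }B_{r_2},\quad\zeta\ge0\text{ in }B_{r_3},\quad\zeta\le0\text{ outside }B_{r_3},\quad\zeta=0\text{ outside }B_{r_4}.
\]
By scaling its negative part we arrange that $\int X^q\zeta\,d\mu=0$. Then also $\int Y^q\zeta\,d\mu=0$, since $X$ and $Y$ have the same mass in $B_{r_1}$. Put
\[
 A(w,\varphi)=\iint|w(x)-w(y)|^{p-2}(w(x)-w(y))(\varphi(x)-\varphi(y))k(x,y)\,dx\,dy+c\int w^{p-1}\varphi\,dx .
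\]
For radial functions of finite energy this converges absolutely by H\"older's inequality. Differentiating the quotient along $X(1+\varepsilon\zeta)$ and along $Y(1+\varepsilon\zeta)$ gives
\begin{equation}\label{eq:EL}
 A(X,X\zeta)=A(Y,Y\zeta)=0 .
\end{equation}
We now compute the sign of $A(Z,Z\zeta)$ in two ways.

\emph{Comparison with $X$.} The function $Z\zeta=X\zeta$ vanishes outside $B_{r_4}$, and $Z=X$ in $B_{r_5}$. Subtracting the first identity in \eqref{eq:EL}, we get
\[
 A(Z,Z\zeta)=2\int_{B_{r_4}}H X\zeta\,dx,
\]
where
\[
 H(x)=\int_{|y|>r_5}\bigl[(X(x)-Y(y))^{p-1}-(X(x)-X(y))^{p-1}\bigr]k(x,y)\,dy .
\]
The bracket lies between $0$ and $X(y)^{p-1}$, so $H$ is bounded in $B_{r_4}$. Since $p\le2$, the bracket is a nonincreasing function of $X(x)$, and hence it is nondecreasing in $|x|$. By \eqref{eq:mono}, the function $\omega=HX^{1-q}|x|^\beta$ is nondecreasing in $|x|$. It is strictly increasing unless $X=Y$ outside $B_{r_5}$. The choice of $\zeta$ now gives
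\begin{equation}\label{eq:neg}
 A(Z,Z\zeta)=2\int_{B_{r_4}}(\omega-\omega(r_3))X^q\zeta\,d\mu\le0,
\end{equation}
with strict inequality unless $X=Y$ outside $B_{r_5}$.

\emph{Comparison with $Y$.} The function $\varphi=Z(1-\zeta)=Y(1-\zeta)$ is nonnegative, is not identically zero, and vanishes in $B_{r_2}$. We use $A(w,w)=\En(w)$, the second identity in \eqref{eq:EL}, and the fact that $Z=Y$ outside $B_{r_1}$. This gives
\begin{align*}
 A(Z,Z\zeta)&=\En(Z)-\En(Y)-A(Z,\varphi)+A(Y,\varphi)\\
 &=\En(Z)-\En(Y)+2\int_{|y|>r_2}\varphi(y)P(y)\,dy,
\end{align*}
where
\[
 P(y)=\int_{B_{r_1}}\bigl[(X(x)-Y(y))^{p-1}-(Y(x)-Y(y))^{p-1}\bigr]k(x,y)\,dx .
\]
By \eqref{eq:XY}, Lemma \ref{lem:inner} applies in $B_{r_1}$ with $\rho_1=X^q$, $\rho_0=Y^q$ and $t=Y(y)$ in \eqref{eq:psi}. It shows that $P\ge0$, and that $P>0$ unless $X=Y$ in $B_{r_1}$. Together with \eqref{eq:ZY} this yields $A(Z,Z\zeta)\ge0$, with strict inequality unless $X=Y$ in $B_{r_1}$.

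Comparing with \eqref{eq:neg}, we conclude that $X=Y$. Thus $\max(h_{u_0},h_{u_1})=h_{u_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Minimizers exist by \cite{BMS,MM}, and the quotient is invariant under the stated transformations. By the rearrangement facts above, every minimizer is a multiple of a profile, after a translation if $\beta=0$. So it suffices to show that two profiles $u_0,u_1$ which attain $S(\infty)$, with $c=0$, differ by a dilation.

The dilations $u(v)\mapsto t^{1/q}u(tv)$ preserve $\K$ and the energy. We may therefore assume that $M_{u_0}(1)=M_{u_1}(1)=1/2$. Both profiles are then positive on an interval to the right of $v=1$, and \eqref{eq:recover} gives
\[
 \int_1^\infty(h_{u_0}-h_{u_1})=0 .
\]
So either the rates agree on $(1,\infty)$, or each of them exceeds the other somewhere. In both cases Proposition \ref{pr:comp} applies to $(u_0,u_1)$ and to $(u_1,u_0)$. Hence $h_{u_0}=h_{u_1}$, and $u_0=u_1$.
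\end{proof}

\section{Ground states and extremals on balls}\label{sec:apps}
\begin{proof}[Proof of Theorem \ref{th:apps}\textup{(i)}]
Take $c=1$ and $\beta=0$. A sequence of symmetric decreasing functions which is bounded in $W^{s,p}(\R^N)$ is precompact in $L^q$, by local compactness and the bound $u(x)\le C|x|^{-N/p}$. So \eqref{eq:ground} is attained. By rearrangement, each minimizer is a multiple of a translate of a profile which attains $S(\infty)$.

Let $u$ be such a profile, and put $b=N(1-p/q)$. The function $t^{N/q}u(tx)$ has unit $L^q$ norm, and its energy is $t^{sp-b}[u]_{s,p}^p+t^{-b}\|u\|_p^p$. The derivative at $t=1$ vanishes, so
\begin{equation}\label{eq:poh}
 \|u\|_p^p=\Bigl(1-\frac b{sp}\Bigr)S(\infty).
\end{equation}

Suppose that $u_0\ne u_1$ are two minimizing profiles. After relabeling, $h_{u_0}>h_{u_1}$ at some point. Proposition \ref{pr:comp} and \eqref{eq:recover} give $M_{u_0}\le M_{u_1}$. For $\tau>0$ set
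\[
 m_i(\tau)=\int_0^\infty\min(u_i^q,\tau)\,dv=1-\sup_{v>0}\bigl(M_{u_i}(v)-\tau v\bigr).
\]
Then $m_0\ge m_1$. With $\kappa=p/q\in(0,1)$ we have
\[
 \|u_i\|_p^p=\kappa(1-\kappa)\int_0^\infty m_i(\tau)\tau^{\kappa-2}\,d\tau .
\]
By \eqref{eq:poh} these two integrals are equal, so $m_0=m_1$. The right derivative of $m_i$ is the distribution function of $u_i^q$. Thus $u_0=u_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:apps}\textup{(ii)}]
Take $c=0$. The assumptions allow us to choose $\tilde q\in(q,p^*)$ with $\beta<N(1-q/\tilde q)$. By H\"older's inequality, $L^{\tilde q}(B_1)$ embeds in $L^q(B_1,\mu)$. So $X(B_1)$ embeds compactly in $L^q(B_1,\mu)$, and \eqref{eq:ball} is attained. Scaling gives
\[
 S(R)=R^{N-sp-(N-\beta)p/q}\,S(1),
\]
which is strictly decreasing in $R$.

Every minimizer is a multiple of a function which is symmetric decreasing about some point. This point is the origin. For $\beta>0$ this follows from rearrangement. For $\beta=0$, any other center would confine the support to a ball of radius less than one, contrary to the strict monotonicity of $S$.

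Let $u_0,u_1\in\K$ attain $S(1)$. For $R>1$ let $u_R$ be the normalized dilate of $u_1$ which attains $S(R)$. Suppose that $h_{u_0}>h_{u_R}$ at some point. Then Proposition \ref{pr:comp} gives $h_{u_R}\le h_{u_0}$ everywhere. So $u_R$ vanishes outside $B_1$, which contradicts $S(R)<S(1)$.

Hence $h_{u_0}\le h_{u_R}$, and $M_{u_R}\le M_{u_0}$. Letting $R\downarrow1$ gives $M_{u_1}\le M_{u_0}$. Exchanging the two profiles, we obtain $u_0=u_1$.
\end{proof}

\section{The Hardy--Littlewood--Sobolev inequality}\label{sec:hls}
In this section $\lambda,p,r$ are as in Theorem \ref{th:hls}, so $p$ may exceed two. We take $\beta=0$ and write $k=k_\lambda$ and $Tg=|\cdot|^{-\lambda}*g$. Masses, rates and joins are formed with the exponent $p$ for the first member of a pair and with the exponent $r$ for the second.

By \cite[Theorem~2.3]{Lieb}, optimal pairs exist, and each of them belongs to $\K_p\times\K_r$ after a translation and multiplication by constants. Equality in H\"older's inequality shows that, for such a pair,
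\begin{equation}\label{eq:hlsEL}
 Tg=C_*f^{p-1},\qquad Tf=C_*g^{r-1}.
\end{equation}
Profiles are locally bounded away from the origin, so their potentials are continuous there. Hence $f$ and $g$ are positive and continuous away from the origin.

The rates of the two members of a pair cross at different radii, so we cannot use the intervals \eqref{eq:blocks}. Since $I$ is finite on discontinuous functions, we use a fine grid instead.

\begin{proposition}\label{pr:hlsjoin}
If $(f_0,g_0)$ and $(f_1,g_1)$ are optimal pairs in $\K_p\times\K_r$, then so is $(f_0\sqcup f_1,g_0\sqcup g_1)$.
\end{proposition}
\begin{proof}
We prove that
\begin{equation}\label{eq:hlsjoin}
 I(f_0\sqcup f_1,g_0\sqcup g_1)+C_*\ge I(f_0,g_0)+I(f_1,g_1)
\end{equation}
for arbitrary profiles. By Lemma \ref{lem:cont} and \eqref{eq:hls}, both sides are continuous. So we may assume that all four profiles are constant on $(0,\varepsilon)$, positive on $(0,L)$ and zero beyond $L$.

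\emph{The discrete problem.} Divide $(0,L)$ into cells $Q_1,\dots,Q_n$ of length $\delta=L/n<\varepsilon$. Let $k_{ij}$ be the mean of $k$ over $Q_i\times Q_j$. Put $\tilde k_{jj}=\max(k_{jj},k_{j-1,j})$ for $j\ge2$, and $\tilde k_{ij}=k_{ij}$ for all other entries. The matrix $\tilde k$ is symmetric, and \eqref{eq:mono} gives
\begin{equation}\label{eq:ktilde}
 \tilde k_{1j}\le\tilde k_{2j}\le\dots\le\tilde k_{jj}.
\end{equation}
For step functions with values $f(i)$ and $g(j)$ on the cells, set
\[
 \tilde I(f,g)=\delta^2\sum_{i,j}f(i)g(j)\tilde k_{ij}.
\]

A positive step function $f$ of unit norm is determined by its cell masses $m_i=\delta f(i)^p$. Put $M_i=m_1+\dots+m_i$. We use the coordinates $a_i=\log(M_i/M_{i-1})>0$, $2\le i\le n$, which can be prescribed freely. Raising $a_j$ by $\eta$ multiplies $m_1,\dots,m_{j-1}$ by $e^{-\eta}$, increases $m_j$, and leaves the later masses unchanged. Define coordinates $b_i$ for $g$ in the same way, with the exponent $r$.

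Replace each of the four profiles by the step function with the same cell masses. Its coordinates are the integrals of the rate over the cells. For each of
\[
 a_2,\ b_2,\ a_3,\ b_3,\ \dots,\ a_n,\ b_n ,
\]
in this order, choose the smaller or the larger of its values for the two given pairs. This defines a cube of pairs of normalized step functions, in which the given pairs are opposite vertices.

The given profiles are nonincreasing, so they satisfy
\begin{equation}\label{eq:theta}
 \vartheta_i:=m_i/M_i=1-e^{-a_i}\le1/i .
\end{equation}
This condition involves only $a_i$, so it holds at every vertex. The same is true for the second member of the pair.

\emph{Verification of \eqref{eq:P} for $-\tilde I$.} Let $\Delta f$ be the change in $f$ caused by raising $a_i$. It is supported in the first $i$ cells. We claim that
\begin{equation}\label{eq:pos}
 \sum_l\Delta f(l)\,\tilde k_{lj}\ge0\qquad\text{for }j\ge i .
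\end{equation}
As $\vartheta=\vartheta_i$ varies, $M_i$ stays fixed, and so do the numbers $w_l=m_l/M_{i-1}$, $l<i$, whose sum is one. We have
\[
 \sum_{l\le i}m_l^{1/p}\tilde k_{lj}=M_i^{1/p}\Bigl(\vartheta^{1/p}\tilde k_{ij}+(1-\vartheta)^{1/p}\sum_{l<i}w_l^{1/p}\tilde k_{lj}\Bigr).
\]
By \eqref{eq:ktilde} and H\"older's inequality, the last sum is at most $(i-1)^{1-1/p}\tilde k_{ij}$. So the $\vartheta$-derivative of the bracket is at least
\[
 \frac{\tilde k_{ij}}p\Bigl[\Bigl(\frac1\vartheta\Bigr)^{1-1/p}-\Bigl(\frac{i-1}{1-\vartheta}\Bigr)^{1-1/p}\Bigr].
\]
This is nonnegative for $\vartheta\le1/i$, which proves \eqref{eq:pos}.

The change in $\tilde I$ caused by raising $a_i$ is $\tilde I(\Delta f,g)$. Raising a later coordinate $a_j$ by $\eta$ multiplies it by exactly $e^{-\eta/p}$. Raising a later coordinate $b_j$, $j\ge i$, by $\eta$ replaces $g$ by $e^{-\eta/r}g+\varphi$, where $\varphi\ge0$ vanishes on the first $j-1$ cells. By \eqref{eq:pos}, the new change is at least $e^{-\eta/r}\tilde I(\Delta f,g)$. The same reasoning applies when the earlier coordinate is $b_i$. So $-\tilde I$ satisfies \eqref{eq:P}, with the factor $e^{-\eta/p}$ for a coordinate $a_j$ and $e^{-\eta/r}$ for a coordinate $b_j$.

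Lemma \ref{lem:cube} gives a vertex $\xi^*$ with
\begin{equation}\label{eq:disc}
 \tilde I(\one)+\tilde I(\xi^*)\ge\tilde I(\xi)+\tilde I(\one-\xi),
\end{equation}
where $\xi$ and $\one-\xi$ are the two discretized pairs.

\emph{The limit $\delta\downarrow0$.} Every function in the cube is constant on the cells contained in $(0,\varepsilon)$. With \eqref{eq:theta} this gives $m_i/\delta\le2/\varepsilon$ for all $i$. Hence, uniformly on the cube,
\[
 0\le\tilde I-I\le C_\varepsilon\iint_{\substack{0<v,v'<L\\|v-v'|<2\delta}}k\,dv\,dv'\longrightarrow0 .
\]
Also $I(\xi^*)\le C_*$. The four discretized profiles converge in norm to the original ones.

The cell averages of the rates converge almost everywhere and in $L^1$ away from zero. By the formula $m_i=M_i(1-e^{-a_i})$, the two functions at the vertex $\one$ therefore converge almost everywhere to the two joins. All these functions have norm one, so they converge in norm. Now \eqref{eq:disc} gives \eqref{eq:hlsjoin}.
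\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hls}]
Let $(f_0,g_0)$ and $(f_1,g_1)$ be optimal pairs in $\K_p\times\K_r$. After dilating the pairs, we may assume that $M_{f_0}(1)=M_{f_1}(1)=1/2$. The continuous function $h_{f_0}-h_{f_1}$ then has integral zero on $(1,\infty)$. So it vanishes at a point, which corresponds to a sphere $|x|=z$. From now on we write values on this sphere as $f(z)$, $M_f(z)$, and so on. We will show that $f_0\sqcup f_1=f_0$. By symmetry the join also equals $f_1$, and the theorem follows.

Let $\hat f,\hat g$ be the multiples of $f_0\sqcup f_1$ and $g_0\sqcup g_1$ which have the same masses in $B_z$ as $f_0$ and $g_0$. They form an optimal pair by Proposition \ref{pr:hlsjoin}. As in \eqref{eq:XY},
\[
 \hat f(z)=f_0(z),\qquad M_{\hat g}\le M_{g_0}\ \text{ in }B_z,\qquad\hat g\ge g_0\ \text{ outside }B_z .
\]
Put $\ell=M_{f_0}(z)f_0(z)^{1-p}=M_{\hat f}(z)\hat f(z)^{1-p}$ and
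\[
 G(f,g)=\ell\,Tg(z)-\int_{B_z}f\,Tg\,dx .
\]
By \eqref{eq:hlsEL}, $G(f_0,g_0)=G(\hat f,\hat g)=0$. Cut at the sphere of radius $z$, and set $f=\hat f|f_0$ and $g=\hat g|g_0$. These functions have norm one, so $I(f,g)\le I(f_0,g_0)$.

Subtracting $G(\hat f,\hat g)$ gives
\[
 G(f,g)=-\int_{|y|>z}(\hat g-g_0)(y)\Bigl[\ell\,k(z,y)-\int_{B_z}\hat f(x)k(x,y)\,dx\Bigr]dy .
\]
Since $\hat f$ is nonincreasing, $\ell\ge\int_{B_z}\hat f$. So the bracket is positive by \eqref{eq:mono}. Thus $G(f,g)\le0$, with strict inequality unless $\hat g=g_0$ outside $B_z$.

Subtracting $G(f_0,g_0)$ instead gives
\[
 G(f,g)=\ell\,T(g-g_0)(z)+\int_{|x|>z}f_0\,T(g-g_0)\,dx+I(f_0,g_0)-I(f,g).
\]
Apply Lemma \ref{lem:inner} in $B_z$ with $\psi(\rho)=\rho^{1/r}$, $\rho_1=\hat g^r$ and $\rho_0=g_0^r$. It shows that $T(g-g_0)\ge0$ for $|x|>z$, with strict inequality unless $\hat g=g_0$ in $B_z$. By continuity, $T(g-g_0)(z)\ge0$ as well. Thus $G(f,g)\ge0$, with strict inequality unless $\hat g=g_0$ in $B_z$.

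It follows that $\hat g=g_0$ everywhere. So $g_0\sqcup g_1=g_0$, and \eqref{eq:hlsEL} gives $f_0\sqcup f_1=f_0$. The last assertion of the theorem follows from the second identity in \eqref{eq:hlsEL}.
\end{proof}

\end{document}
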